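\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\eps}{\varepsilon}

\title[Critical Poincar\'e--Sobolev inequalities]{Existence and nonexistence of extremal functions in critical Poincar\'e--Sobolev inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Poincar\'e--Sobolev inequality, sharp constant, extremal function, isoperimetric profile, critical Neumann problem}

\begin{document}

\begin{abstract}
On a smooth bounded domain of \(\R^n\), the sharp constant in
\[
 c\,\norm{u-\bar u}_{\frac{np}{n-p}}\le\norm{\nabla u}_p
\]
is known to be achieved when \(1<p\le\frac{n+1}2\). We prove that on every such domain it is not achieved when \(p\) is close to \(n\), and that it is then the Sobolev constant of the half-space. The exponent up to which all domains have extremal functions is \(\frac n2+(\frac14+o(1))(\frac{2n}\pi)^{3/4}\). For the inequality modulo constants, all domains have extremal functions when \(p<\frac{n(n+1)}{2n+1}\), and this range is optimal for \(n=3\). The corresponding Neumann problem has nevertheless a nontrivial solution whenever \(p\le\frac{n+1}2\); this covers \(-\Delta u=u^5\) on every smooth bounded domain of \(\R^3\).
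\end{abstract}

\maketitle

\section{Introduction}

Let \(n\ge2\), \(p\in(1,n)\) and \(q=\frac{np}{n-p}\). By a \emph{domain} we mean a bounded connected open set \(\Omega\subset\R^n\) with \(\mathcal C^2\) boundary. Every \(u\in\mathrm W^{1,p}(\Omega)\), with average \(\bar u\), satisfies the Poincar\'e--Sobolev inequality
\begin{equation}\label{ineqAverage}
 c_p(\Omega)\norm{u-\bar u}_q\le\norm{\nabla u}_p,
\end{equation}
where \(c_p(\Omega)>0\) denotes the largest possible constant. Our subject is the existence of a nonconstant function for which equality holds.

Let \(S\) be the sharp constant in the inequality \(S\norm u_q\le\norm{\nabla u}_p\) on \(\R^n\), found by T.~Aubin \cite{Aubin} and G.~Talenti \cite{Talenti}, and let \(S_+=2^{-1/n}S\) be the constant of the half-space. Concentration at a boundary point gives \(c_p(\Omega)\le S_+\), and the constant is achieved when this inequality is strict. Extremal functions were obtained on every domain by P.~Gir\~ao and T.~Weth \cite{GW} for \(p=2\), and by A.\,V.~Demyanov and A.\,I.~Nazarov \cite{DN} for \(1<p<\frac{n+1}2+\beta\), where \(\beta>0\) depends on \(\Omega\); see also the survey \cite{KNP}. V.~Bouchez and J.~Van Schaftingen \cite{BVS} settled the endpoint \(p=1\), again affirmatively. To our knowledge the question has remained open for the other exponents. The answer turns out to be negative on every domain.

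\begin{theorem}\label{thmLarge}
For every domain \(\Omega\subset\R^n\) there exists \(p_\Omega<n\) such that, if \(p_\Omega<p<n\), then \(c_p(\Omega)=S_+\) and \(c_p(\Omega)\) is not achieved.
\end{theorem}

The exponent \(p_\Omega\) has to depend on \(\Omega\), since for fixed \(p\) the constant of a long ellipsoid is small. It remains to find how far the existence theorem extends. Let \(p_n\) be the largest number in \([1,n]\) such that \(c_p(\Omega)\) is achieved for every \(p\in(1,p_n)\) and every domain \(\Omega\subset\R^n\).

\begin{theorem}\label{thmRange}
For every \(n\ge2\), \(\frac{n+1}2<p_n<n\). As \(n\to\infty\),
\[
 p_n=\frac n2+\Bigl(\frac14+o(1)\Bigr)\Bigl(\frac{2n}\pi\Bigr)^{3/4}.
\]
Moreover, if \(\eps>0\) and \(n\) is large enough, the constant of the ball is not achieved for any \(p\ge\frac n2+(\frac14+\eps)(\frac{2n}{\pi})^{3/4}\).
\end{theorem}

\bigbreak

The average can be replaced by the best approximation by a constant:
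\begin{equation}\label{ineqMinimal}
 d_p(\Omega)\min_{\lambda\in\R}\norm{u-\lambda}_q\le\norm{\nabla u}_p .
\end{equation}
The sharp constant satisfies \(c_p(\Omega)\le d_p(\Omega)\le S_+\), and the nonexistence statements above carry over to it. Demyanov and Nazarov \cite[theorem 7.4]{DN} proved that \(d_p(\Omega)\) is achieved below an explicit exponent, which is about \(1.55\) for \(n=3\) and about \(0.38\,n\) for large \(n\). We obtain

\begin{theorem}\label{thmMinimal}
If \(\Omega\subset\R^n\) is a domain and \(1<p<\frac{n(n+1)}{2n+1}\), then \(d_p(\Omega)\) is achieved.
\end{theorem}

By theorem~\ref{thmRange}, this bound is optimal to leading order as \(n\to\infty\). In dimension three it is exactly optimal.

\begin{theorem}\label{thmBall}
If \(B\subset\R^3\) is a ball, then \(d_p(B)\) is achieved if and only if \(p<\frac{12}7\). For \(\frac{12}7\le p<3\), one has \(d_p(B)=S_+\).
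\end{theorem}

\bigbreak

Up to normalization, extremal functions of \eqref{ineqMinimal} are weak solutions of
\begin{equation}\label{eqNeumann}
 -\Delta_pu=\abs u^{q-2}u\ \text{ in }\Omega,\qquad \abs{\nabla u}^{p-2}\partial_\nu u=0\ \text{ on }\partial\Omega .
\end{equation}
For \(p=2\) and \(n\ge4\), solutions on general domains go back to M.~Comte and M.\,C.~Knaap \cite{CK}; see also A.~Salda\~na and H.~Tavares \cite{ST}. For \(p=2\) and \(n=3\) we know of no result that covers all domains, and theorem~\ref{thmBall} shows that minimization cannot provide one. There is however always a solution.

\begin{theorem}\label{thmNeumann}
If \(\Omega\subset\R^n\) is a domain and \(1<p\le\frac{n+1}2\), then \eqref{eqNeumann}  has a weak solution \(u\in\mathrm W^{1,p}(\Omega)\setminus\{0\}\).
\end{theorem}

\bigbreak

The constants \(c_p\) and \(d_p\) are defined in the same way on a closed manifold. Nonexistence was proved in \cite{DN} on the round sphere for \(p\ge\frac{n+1}2\). When the scalar curvature is positive somewhere, \(d_p\) is shown in \cite[theorem 6.1]{DN} to be achieved below an exponent which is about \(0.27\,n\) for large \(n\).

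\begin{theorem}\label{thmManifold}
Let \(M\) be a smooth closed connected Riemannian manifold of dimension \(n\ge2\). If \(p\) is close enough to \(n\), then \(c_p(M)=d_p(M)=S\) and neither constant is achieved. If the scalar curvature is positive at some point and \(1<p<\frac{n(n+2)}{3n+2}\), then \(d_p(M)\) is achieved.
\end{theorem}

We do not compute \(p_n\) in a fixed dimension, and we do not describe all the exponents for which a general domain has an extremal function.

The nonexistence proofs use rearrangement to reach a one-dimensional problem, which we split into two Hardy inequalities without losing the sharp constant. The comparison of these with the inequality of G.\,A.~Bliss \cite{Bliss} is classical (see V.\,M.~Manakov \cite{Manakov}). The existence part of theorem~\ref{thmRange} combines the harmonic transplantation of J.~Hersch \cite{Hersch}, a choice of origin as in H.\,F.~Weinberger \cite{Weinberger}, and the idea, familiar from R.~Schoen \cite{Schoen}, that the constant term of a Green function decides the strict inequality. The compactness argument for theorem~\ref{thmNeumann} follows M.~Struwe \cite{Struwe}.

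\section{Preliminaries}

We write \(p'\) and \(q'\) for the conjugate exponents, and
\[
 \alpha=\frac nq=\frac{n-p}p,\qquad\gamma=\alpha p'=\frac{n-p}{p-1},\qquad\sigma=\tfrac12\mathcal H^{n-1}(\mathbf S^{n-1}).
\]
Both \(c_p\) and \(d_p\) are invariant under similarities. The minimum in \eqref{ineqMinimal} is reached at \(\lambda=0\) exactly when \(\int_\Omega\abs u^{q-2}u=0\).

By P.~Cherrier \cite{Cherrier}, for every \(\eps>0\) there exists \(C_\eps\) such that
\begin{equation}\label{eqCherrier}
 (S_+^p-\eps)\norm u_q^p\le\norm{\nabla u}_p^p+C_\eps\norm u_p^p\qquad\text{for }u\in\mathrm W^{1,p}(\Omega).
\end{equation}
We need the following standard consequence (compare \cite[proposition 7.1]{DN}).

\begin{lemma}\label{lemCC}
Let \(e\) be \(c_p(\Omega)\) or \(d_p(\Omega)\). Assume that \(\norm{u_m}_q=1\), \(\norm{\nabla u_m}_p\to e\), \(u_m\rightharpoonup u\) in \(\mathrm W^{1,p}(\Omega)\), and that \(\int u_m=0\) or \(\int\abs{u_m}^{q-2}u_m=0\) respectively. If \(u\neq0\), then \(u\) is extremal. If \(u=0\), then \(e=S_+\). In particular \(e\) is achieved if \(e<S_+\).
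\end{lemma}

\begin{proof}
The constraint passes to the limit by Rellich's theorem. Apply \eqref{eqCherrier} to \((\abs{u_m}-k)_+\) and lower semicontinuity to \(\min(\abs{u_m},k)\). The function \(\abs t^q-(\abs t-k)_+^q\) has subcritical growth. Letting \(m\to\infty\), \(k\to\infty\) and \(\eps\to0\) in this order, we thus get
\[
 \norm{\nabla u}_p^p+S_+^p\bigl(1-\norm u_q^q\bigr)^{p/q}\le e^p .
\]
Both claims follow, since \(e\le S_+\) and \(1-(1-\norm u_q^q)^{p/q}\le\norm u_q^p\).
\end{proof}

The isoperimetric profile \(I(v)\) of \(\Omega\) is the infimum of the relative perimeters of its subsets of measure \(v\). It satisfies \(I(v)=I(\abs\Omega-v)\) and \(I(v)\ge c\min(v,\abs\Omega-v)^{1-1/n}\). The decreasing rearrangement \(u^*\) of \(u\in\mathrm W^{1,p}(\Omega)\) is locally absolutely continuous on \((0,\abs\Omega)\), and the P\'olya--Szeg\H o inequality reads (see \cite{CEG})
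\begin{equation}\label{eqPS}
 \int_0^{\abs\Omega}\abs{I\,(u^*)'}^p\le\int_\Omega\abs{\nabla u}^p .
\end{equation}
The profile of the half-space is \(I_0(v)=\sigma^{1/n}(nv)^{1-1/n}\), and
\[
 \int_v^\infty I_0^{-p'}=\sigma^{1-p'}\tau(v),\qquad\text{where}\quad\tau\Bigl(\frac{\sigma r^n}n\Bigr)=\frac{r^{-\gamma}}\gamma .
\]
For radial functions, the Sobolev inequality of the half-space is Bliss's inequality \cite{Bliss}: if \(w\) is nonincreasing, locally absolutely continuous on \((0,\infty)\) and tends to \(0\) at infinity, then
\begin{equation}\label{eqBliss}
 S_+\norm w_q\le\norm{I_0w'}_p .
\end{equation}
The extremal functions are \(w(v)=a(1+bv^{p'/n})^{-\alpha}\), with \(a,b>0\).

We say that a weight \(J\colon(0,\ell)\to(0,\infty)\), with \(\ell<\infty\), is \emph{\(p\)--admissible} if
\[
 \int_v^\ell J^{-p'}\le\int_v^\infty I_0^{-p'}\qquad\text{for every }v\in(0,\ell).
\]

\begin{lemma}\label{lemAdmissible}
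Let \(J\) be \(p\)--admissible on \((0,\ell)\).
\begin{enumerate}
\item If \(w\not\equiv0\) is nonincreasing and locally absolutely continuous, \(w(\ell^-)=0\) and \(Jw'\in\mathrm L^p\), then \(S_+\norm w_q<\norm{Jw'}_p\).
\item The weight \(J\) is \(r\)--admissible for every \(r\in(p,n)\).
\end{enumerate}
\end{lemma}

\begin{proof}
Write \(w(v)=f(\int_v^\ell J^{-p'})\), where \(f\) is nondecreasing and is extended by a constant if necessary. The function \(\tilde w(v)=f(\int_v^\infty I_0^{-p'})\) satisfies \(\tilde w\ge w\) on \((0,\ell)\) and \(\norm{I_0\tilde w'}_p=\norm{f'}_p=\norm{Jw'}_p\). We apply \eqref{eqBliss} to it. Equality in the conclusion would force \(\tilde w\) to be extremal and to vanish on \((\ell,\infty)\), which is impossible.

Next let \(h=I_0/J\) on \((0,\ell)\) and \(h=0\) elsewhere. Admissibility means that \(\int_v^\infty(h^{p'}-1)I_0^{-p'}\le0\) for every \(v>0\). By Fubini's theorem this remains true after multiplying the integrand by the positive increasing function \(I_0^{p'-r'}\). By concavity, \(h^{r'}-1\le\frac{r'}{p'}(h^{p'}-1)\), which proves (2).
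\end{proof}

\section{Nonexistence for large exponents}

\subsection{A sufficient condition}

\begin{proposition}\label{propCriterion}
If \(J_p(v)=(1-v/\abs\Omega)^{-1/p'}I(v)\) is \(p\)--admissible on \((0,\abs\Omega)\), then every nonconstant \(u\in\mathrm W^{1,p}(\Omega)\) satisfies
\[
 S_+\norm{u-\bar u}_q<\norm{\nabla u}_p .
\]
The same conclusion holds for every exponent \(r\in(p,n)\) in place of \(p\).
\end{proposition}

\begin{proof}
We may assume that \(\abs\Omega=1\). With \(g=-(u^*)'\ge0\), one has \(u^*-\bar u=w_1-w_2\), where
\[
 w_1(v)=\int_v^1(1-s)g(s)\,ds,\qquad w_2(v)=\int_0^vs\,g(s)\,ds .
\]
Since \(w_1,w_2\ge0\) and \(q>p\),
\[
 \norm{u-\bar u}_q^p\le\bigl(\norm{w_1}_q^q+\norm{w_2}_q^q\bigr)^{p/q}\le\norm{w_1}_q^p+\norm{w_2}_q^p .
\]
Lemma~\ref{lemAdmissible}, applied to \(w_1\) and to \(w_2(1-\cdot)\), and the symmetry of \(I\) give
\[
 S_+^p\norm{w_1}_q^p<\int_0^1(1-s)(Ig)^p\,ds,\qquad S_+^p\norm{w_2}_q^p<\int_0^1s\,(Ig)^p\,ds .
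\]
We add these inequalities and use \eqref{eqPS}. The last statement follows from the second part of the lemma, since \(J_r\ge J_p\).
\end{proof}

\subsection{Lower estimate on the isoperimetric profile}

\begin{lemma}\label{lemProfile}
For every domain there exists \(C\) such that, for \(v>0\) small, \(I(v)\ge(1-Cv^{\frac1{2n}})I_0(v)\).
\end{lemma}

\begin{proof}
In a ball of small radius \(\rho\), the boundary can be flattened by a \((1+C\rho)\)--bi-Lipschitz map. Therefore \((1-C\rho)I_0(1)\norm f_{\frac n{n-1}}\le\int_\Omega\abs{Df}\) for \(f\in\mathrm{BV}(\Omega)\) supported in such a ball. Take a partition of unity \((\varphi_i)\) subordinate to balls of radius \(\rho\), with \(\sum\abs{\nabla\varphi_i}\le C/\rho\), and sum the inequalities for \(f=\varphi_i\chi_E\). This yields
\[
 (1-C\rho)I_0(\abs E)\le\int_\Omega\abs{D\chi_E}+\frac C\rho\abs E,
\]
and we choose \(\rho=\abs E^{\frac1{2n}}\).
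\end{proof}

\begin{proof}[Proof of theorem~\ref{thmLarge}]
Assume that \(\abs\Omega=1\) and \(\gamma\le\frac14\). Since \((1-\frac1n)p'=1+\frac\gamma n\), lemma~\ref{lemProfile} and the relative isoperimetric inequality give
\[
 (1-s)I(s)^{-p'}-I_0(s)^{-p'}\le Cs^{-1+\frac1{4n}}+C(1-s)^{-\frac1{4n}}\qquad\text{for }s\in(0,1),
\]
with \(C\) independent of \(p\). The right-hand side is integrable. On the other hand, \(\int_1^\infty I_0^{-p'}\ge c/\gamma\) tends to infinity as \(p\to n\). Hence \(J_p\) is \(p\)--admissible for \(p\) close to \(n\), and proposition~\ref{propCriterion} applies.
\end{proof}

\section{Extremal functions on all domains}

In this section \(p>\frac{n+1}2\), that is, \(\delta=1-\gamma>0\). We have
\begin{equation}\label{eqPDelta}
 p=\frac{n+1}2+\frac{(n-1)\delta}{2(2-\delta)} .
\end{equation}
The letter \(C\) stands for absolute constants.

\subsection{Coordinates on the ball}
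The map \(x\mapsto(2x,1-\abs x^2)/(1+\abs x^2)\) sends the unit ball \(B\) conformally onto a hemisphere. We write the image of \(x\) as \((\cos\theta,s\omega)\), where \(s=\sin\theta\) and \(\omega\in\mathbf S^{n-1}_+=\{\omega\in\mathbf S^{n-1}:\omega_n>0\}\). Then
\[
 \cos\theta=\frac{2x_1}{1+\abs x^2},\qquad\abs{\nabla\theta}=\frac2{1+\abs x^2}=1+s\omega_n .
\]
If \(M_j(s)\) is the average of \((1+s\omega_n)^{-j}\) over \(\mathbf S_+^{n-1}\), then
\begin{equation}\label{eqCoarea}
 \int_BF(\theta)\abs{\nabla\theta}^j\,dx=\sigma\int_0^\pi F(\theta)s^{n-1}M_{n-j}(s)\,d\theta .
\end{equation}
The sets \(E_\theta=\{x\in B:\theta(x)<\theta\}\) are cut off by spheres or hyperplanes orthogonal to \(\partial B\). By J.~Bokowski and E.~Sperner \cite{BS}, they solve the relative isoperimetric problem in \(B\). With \(V(\theta)=\abs{E_\theta}\), the profile of \(B\) is thus given by
\begin{equation}\label{eqProfile}
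 I(V(\theta))=\sigma s^{n-1}M_{n-1}(s),\qquad V'(\theta)=\sigma s^{n-1}M_n(s).
\end{equation}
For \(\theta\le\frac\pi2\), the set \(E_\theta\) is contained in the ball of radius \(s\) centered at \((\cos\theta)e_1\), so that
\begin{equation}\label{eqVolume}
 V(\theta)\le s^n\abs B .
\end{equation}
Moreover \(I\le I_0\). Indeed, \(v(r)=\abs{B\cap B(e_1,r)}\) satisfies \(v'\le nv/r\) and \(v\le\sigma r^n/n\) by convexity.

We denote by \(\eta\) the average of \(\omega_n\) over \(\mathbf S^{n-1}_+\), and we set \(\delta_n=(2\eta/\pi)^{1/2}\). As \(n\to\infty\),
\begin{equation}\label{eqDeltaN}
 \eta\sim\Bigl(\frac2{\pi n}\Bigr)^{1/2},\qquad\delta_n\sim\Bigl(\frac2\pi\Bigr)^{3/4}n^{-1/4}.
\end{equation}
Finally, the function
\[
 G(\theta)=\frac{\cos\theta}{\gamma s^\gamma}+\frac\delta\gamma\int_0^\theta(\sin t)^\delta\,dt
\]
satisfies \(G'=-s^{-1-\gamma}\), and \(G(\theta)-\theta^{-\gamma}/\gamma\to0\) as \(\theta\to0\).

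\subsection{The case of the ball}

\begin{proposition}\label{propBall}
Let \(\eps>0\). If \(n\) is large and \(\delta=(1+\eps)\delta_n\), then the weight \(J_p\) of the ball is \(p\)--admissible.
\end{proposition}

\begin{proof}
By \eqref{eqProfile}, one has \(\sigma^{p'-1}I^{-p'}dv=K\,d\theta\), where \(K=s^{-1-\gamma}M_nM_{n-1}^{-p'}\). Jensen's inequality gives \(M_{n-1}^{1-p'}\le(1+\eta s)^{1+\gamma}\le e^{2\eta s}\). Also \(M_{n-1}\le1\) and \(M_{n-1}-M_n\ge\eta s(1+s)^{-n}\), so that \(M_n/M_{n-1}\le1-\eta s(1-ns)_+\). Therefore
\[
 K\le s^{-1-\gamma}\bigl(1+\eta s+C\eta s\min(1,ns)\bigr),
\]
and, for \(\theta\le\frac\pi2\),
\[
 \int_\theta^{\pi/2}K\le G(\theta)-G(\tfrac\pi2)+\frac\eta\delta+C\eta\log n .
\]
Consider
\[
 D(v)=\tau(v)-\sigma^{p'-1}\int_v^{\abs B/2}I^{-p'},
\]
which is nondecreasing because \(I\le I_0\). Since \(V(\theta)=\frac\sigma n\theta^n(1+O(\theta))\) and \(\gamma<1\), we have \(\tau(V(\theta))-G(\theta)\to0\) as \(\theta\to0\). As \(G(\frac\pi2)\sim\frac\pi2\delta\) and \(\eta=\frac\pi2\delta_n^2\), it follows that for \(n\) large
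\[
 D\ge G(\tfrac\pi2)-\frac\eta\delta-C\eta\log n\ge\eps\delta_n .
\]
By symmetry and \eqref{eqVolume},
\[
 \sigma^{p'-1}\int_{\abs B/2}^{\abs B}J_p^{-p'}\le\int_0^{\pi/2}s^nK\,d\theta\le C\int_0^{\pi/2}s^{n-2}\,d\theta\le\frac C{\sqrt n}.
\]
For \(n\) large this is less than \(\eps\delta_n\), which gives the required inequality for \(v\le\abs B/2\), since \(J_p\ge I\). It is also less than \(\tau(\abs B)=2^{-\gamma/n}/\gamma\), which gives it for \(v>\abs B/2\).
\end{proof}

\subsection{Upper estimate on the sharp constant}
We first show that an approximate Green function suffices for the strict inequality.

\begin{lemma}\label{lemGreen}
Let \(\psi\in\mathrm L^1(\Omega)\) be locally Lipschitz and bounded from below, and let \(t_0\in\R\). Assume that
\begin{enumerate}
\item[(a)] \(\int_{\{t_1<\psi<t_2\}}\abs{\nabla\psi}^p\le\sigma(t_2-t_1)\) whenever \(t_0\le t_1<t_2\),
\item[(b)] \(\psi^*(v)-\tau(v)\to0\) as \(v\to0\),
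\item[(c)] \(\frac1\sigma\int_{\{\psi<t_0\}}\abs{\nabla\psi}^p-t_0+p\bar\psi<0\).
\end{enumerate}
Then \(c_p(\Omega)<S_+\).
\end{lemma}

\begin{proof}
For \(\lambda>0\), let \(f_\lambda(t)=t\,(1+(t_+/\lambda)^{1/\alpha})^{-\alpha}\). Then \(0<f_\lambda'\le1\), \(f_\lambda(t)\to t\) and \(f_\lambda'(t)\to1\) as \(\lambda\to\infty\), and \(\int_0^\infty(f'_\lambda)^p=\lambda A\) with \(A\) independent of \(\lambda\). We test with \(u=f_\lambda(\psi)\). As \(\lambda\to\infty\), we have \(\bar u\to\bar\psi\) and, by (a),
\begin{equation}\label{eqGreenEnergy}
 \norm{\nabla u}_p^p\le\int_{\{\psi<t_0\}}\abs{\nabla\psi}^p+\sigma(\lambda A-t_0)+o(1).
\end{equation}

The function \(W=f_\lambda\circ\tau\) is extremal in \eqref{eqBliss}, and \(S_+^p\norm W_q^p=\sigma\lambda A\). Its Euler--Lagrange equation says that the probability measure \(\pi_\lambda\) on \((0,\infty)\) with distribution function \((f_\lambda'\circ\tau)^{p-1}\) is proportional to \(W^{q-1}dv\). An integration by parts gives \(\int W\,d\pi_\lambda=\lambda A\). By H\"older's inequality, for a fixed small \(v_0>0\),
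\[
 \frac{\norm{u-\bar u}_q}{\norm W_q}\ge\frac1{\lambda A}\int_0^{v_0}(u^*-\bar u)\,d\pi_\lambda .
\]
The measures \(\pi_\lambda\) concentrate at \(0\). Since \(\abs{u^*-W}\le\abs{\psi^*-\tau}\), and \(W\le\tau(v_0)\) on \((v_0,\infty)\), the last integral is \(\lambda A-\bar\psi+o(1)\) by (b). Hence
\[
 S_+^p\norm{u-\bar u}_q^p\ge\sigma(\lambda A-p\bar\psi)+o(1).
\]
By \eqref{eqGreenEnergy} and (c), this exceeds \(\norm{\nabla u}_p^p\) for \(\lambda\) large.
\end{proof}

\begin{proposition}\label{propAll}
One has \(c_p(\Omega)<S_+\) for every domain \(\Omega\subset\R^n\) in each of the following cases:
\begin{enumerate}
\item \(\delta>0\) is smaller than a constant depending only on \(n\);
\item \(0<\delta\le(1-\eps)\delta_n\), where \(\eps\in(0,1)\) and \(n\) is large enough in terms of \(\eps\).
\end{enumerate}
\end{proposition}

\begin{proof}
We first position the domain. Let \(R(z)=\max_{x\in\bar\Omega}\abs{x-z}\). The continuous vector field
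\[
 z\mapsto\int_\Omega\frac{x-z}{R(z)^2+\abs{x-z}^2}\,dx
\]
points inwards on large spheres, so it has a zero by Brouwer's theorem. After a similarity we may therefore assume that
\begin{equation}\label{eqBalance}
 \Omega\subset B,\qquad e_1\in\partial\Omega,\qquad\int_\Omega\cos\theta\,dx=0 .
\end{equation}
Define \(\rho\in(0,1]\) by \(\abs\Omega=\rho^n\abs B\), and let \(\theta_1=\arcsin\rho\) and \(L=\frac12(1+\rho^2)\rho^{-n/p}\).

Let \(k=s^{-1-\gamma}M_{n-p}^{-1/(p-1)}\). Since \(1-(1+y)^{-j}\ge jy(1+y)^{-j-1}\), we have \((1+s)^{p-n}\le M_{n-p}\le1-(n-p)\eta s(1-ns)_+\), and thus
\begin{equation}\label{eqk}
 \gamma\eta s^{-\gamma}(1-ns)_+\le k-s^{-1-\gamma}\le s^{-\gamma}.
\end{equation}
We apply lemma~\ref{lemGreen} to \(\psi=\Psi(\theta)\) and \(t_0=\Psi(\theta_1)\), where
\[
 \Psi(\theta)=\begin{cases}
 G(\theta)-\int_0^\theta(k-s^{-1-\gamma})&\text{if }\theta\le\theta_1,\\
 t_0+L(\cos\theta-\cos\theta_1)&\text{if }\theta>\theta_1 .
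 \end{cases}
\]
On \((0,\theta_1)\) one has \(\Psi'=-k\) and \(k^ps^{n-1}M_{n-p}=k\). Condition (a) thus follows from \eqref{eqCoarea} and the inclusion \(\Omega\subset B\). Since \(\partial\Omega\) is of class \(\mathcal C^2\) and tangent to \(\partial B\) at \(e_1\), we have \(\abs{\Omega\cap E_\theta}=\frac\sigma n\theta^n(1+O(\theta))\). As \(\gamma<1\), this gives (b).

We now estimate the three terms of (c). Since \(2/(1+r^2)\) is decreasing and \(2r/(1+r^2)\) is increasing on \([0,1]\),
\[
 \frac1\sigma\int_{\{\psi<t_0\}}\abs{\nabla\psi}^p\le2L^p\int_0^\rho\Bigl(\frac{2r}{1+r^2}\Bigr)^pr^{n-p-1}\,dr\le\frac2{n-p}.
\]
Next, \(\Psi(\theta)\le t_0+L(\cos\theta-\cos\theta_1)+(\int_\theta^{\theta_1}k)_+\). By \eqref{eqBalance}, \eqref{eqVolume} and the substitution \(\sin\theta=\rho\sin\phi\), for which \(d\theta\le\rho\,d\phi\),
\[
 \bar\psi\le t_0-L\cos\theta_1+\int_0^{\theta_1}k\,\frac{s^n}{\rho^n}\,d\theta\le t_0-L\cos\theta_1+\frac C{\rho^\gamma\sqrt n}.
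\]
Finally, the left-hand side of \eqref{eqk} is nonincreasing on \((0,\frac\pi2)\), and its integral there is at least
\[
 \gamma\eta\int_0^{1/n}\theta^{-\gamma}(1-n\theta)\,d\theta=\frac{\gamma\eta n^{-\delta}}{\delta(1+\delta)} .
\]
Its integral over \((0,\theta_1)\) is at least \(2\theta_1/\pi\) times this quantity. Hence
\[
 t_0\le\frac{\cos\theta_1}{\gamma\rho^\gamma}-\mu\theta_1,\qquad\text{where}\quad\mu=\frac{\gamma n^{-\delta}}{1+\delta}\,\frac{\delta_n^2}\delta-\frac\delta\gamma .
\]
Altogether, the left-hand side of (c), multiplied by \(\rho^\gamma/p\), is at most
\[
 Z=\frac2{p(n-p)}+\frac C{\sqrt n}+\cos\theta_1\Bigl(\frac1\gamma-\frac{1+\rho^2}{2\rho}\rho^{\gamma/p}\Bigr)-\frac{\mu\theta_1\rho^\gamma}{p'} .
\]

It remains to see that \(Z<0\), uniformly in \(\rho\in(0,1]\). We argue along sequences on which \(\rho\) converges to some \(\rho_\infty\in[0,1]\).

In case (1), \(n\) is fixed and \(\delta\to0\), so that \(\mu\to\infty\). If \(\rho_\infty>0\), the last term of \(Z\) tends to \(-\infty\). If \(\rho_\infty=0\), the third term does, because \(\gamma/p\to\frac2{n+1}<1\). In both situations the other terms are bounded from above.

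In case (2), \(n\to\infty\), eventually \(\mu\ge\eps\delta_n\), and the first two terms of \(Z\) are \(o(\delta_n)\). If \(\rho_\infty<1\), the third term has a negative limit, possibly \(-\infty\). If \(\rho_\infty=1\), it is at most \(\cos\theta_1(\gamma^{-1}-\rho^{\gamma/p})=o(\delta_n)\), whereas the last term is eventually less than \(-\eps\delta_n\).
\end{proof}

\begin{proof}[Proof of theorem~\ref{thmRange}]
For \(p\le\frac{n+1}2\), the constant \(c_p(\Omega)\) is achieved on every domain by \cite{DN}. Proposition~\ref{propAll} and lemma~\ref{lemCC} then give the lower bounds on \(p_n\), in view of \eqref{eqPDelta} and \eqref{eqDeltaN}. Theorem~\ref{thmLarge} gives \(p_n<n\). The statement on the ball, and with it the asymptotic upper bound, follows from propositions~\ref{propBall} and~\ref{propCriterion}.
\end{proof}

\section{The inequality modulo constants}

For \(u\) nonconstant we write \(Q(u)=\norm{\nabla u}_p^p/\min_\lambda\norm{u-\lambda}_q^p\).

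\subsection{Upper estimate on the sharp constant}

\begin{proposition}\label{propBubbles}
For \(\eps>0\) small there exist nonnegative functions \(w_1,w_2,w_3\in\mathrm W^{1,p}(\Omega)\setminus\{0\}\) with disjoint supports such that, if \(i\ne j\), \(s,t\ge0\) and \(s^q+t^q=1\), then
\[
 Q(sw_i-tw_j)\le(s^p+t^p)(S_+^p-g_\eps)\Bigl(1+C\eps^\gamma+C\abs{s^{q-1}-t^{q-1}}^{q'}\eps^{\frac n{q-1}}\Bigr).
\]
Here \(g_\eps\ge c\eps\), and \(g_\eps\ge c\eps\log\frac1\eps\) if \(\gamma=1\). The constants \(c,C>0\) do not depend on \(\eps\), \(s\) and \(t\).
\end{proposition}

\begin{proof}
The mean curvature of \(\partial\Omega\) is positive on a nonempty relatively open set, in which we choose distinct points \(a_1,a_2,a_3\). Let \(V_i(r)=\abs{\Omega\cap B(a_i,r)}\). By the expansion of the volume and of the relative perimeter of small balls (see \cite[proof of proposition 3.3]{BVS}), there exist \(c,v_0>0\) such that
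\begin{equation}\label{eqCurvature}
 V_i'\le I_0(V_i)\bigl(1-cV_i^{1/n}\bigr)\qquad\text{as long as }V_i\le v_0 .
\end{equation}
Let \(v_i(x)=V_i(\abs{x-a_i})\). We take \(v_0\) so small that the sets \(\{v_i\le v_0\}\) are disjoint and \(3v_0<\abs\Omega\).

Let \(W\) be extremal in \eqref{eqBliss} with \(\norm W_q=1\), and set
\[
 W_\eps(v)=\eps^{-\alpha}W(v/\eps^n),\qquad w_i=\bigl(W_\eps(v_i)-W_\eps(v_0)\bigr)_+ .
\]
By \eqref{eqCurvature}, \(\norm{\nabla w_i}_p^p\le S_+^p-g_\eps\), where
\[
 g_\eps=c\eps\int_0^{v_0/\eps^n}\abs{I_0W'}^pv^{1/n}\,dv .
\]
Since \(\abs{I_0W'}^p\) behaves like \(v^{-1-\gamma/n}\) at infinity, \(g_\eps\) satisfies the stated bounds.

We estimate the denominator by duality. Let \(h_i=W_\eps(v_i)^{q-1}\chi_{\{v_i<v_0\}}\). Since \(W_\eps(v_0)=O(\eps^{\gamma-\alpha})\) and \(\int_0^\infty W_\eps^{q-1}=O(\eps^\alpha)\), we have \(\int w_ih_i\ge1-C\eps^\gamma\). Moreover \(\norm{h_i}_{q'}\le1\), and \(\int h_i=O(\eps^\alpha)\) does not depend on \(i\). Let \(h\) be equal to \(s^{q-1}h_i\) on \(\{v_i<v_0\}\), to \(-t^{q-1}h_j\) on \(\{v_j<v_0\}\), and elsewhere to the constant for which \(\int_\Omega h=0\). Then, for every \(\lambda\in\R\),
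\[
 \int_\Omega(sw_i-tw_j-\lambda)h\ge1-C\eps^\gamma,\qquad\norm h_{q'}^{q'}\le1+C\abs{s^{q-1}-t^{q-1}}^{q'}\eps^{\alpha q'}.
\]
As \(\alpha q'=\frac n{q-1}\), H\"older's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thmMinimal}]
The assumption on \(p\) is equivalent to \(\frac n{q-1}>1\), and \(\gamma=\alpha p'>\alpha q'=\frac n{q-1}\). Taking \(t=0\) in proposition~\ref{propBubbles}, we get \(Q(w_1)<S_+^p\) for \(\eps\) small, and lemma~\ref{lemCC} applies.
\end{proof}

\subsection{The three-dimensional ball}
For \(\ell\in(0,\abs\Omega)\), let \(\kappa_p(\ell)>0\) be the largest \(\kappa\) such that \(I/\kappa\) is \(p\)--admissible on \((0,\ell)\). It is nonincreasing in \(\ell\) and, by lemma~\ref{lemAdmissible}, nondecreasing in \(p\).

\begin{proposition}\label{propSplit}
If \(\kappa_p(\ell)^n+\kappa_p(\abs\Omega-\ell)^n\ge1\) for every \(\ell\in(0,\abs\Omega)\), then \(Q(u)>S_+^p\) for every nonconstant \(u\in\mathrm W^{1,p}(\Omega)\).
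\end{proposition}

\begin{proof}
For \(\lambda\) strictly between the essential bounds of \(u\), let
\[
 \ell=\abs{\{u>\lambda\}},\qquad e_\pm=\norm{\nabla(u-\lambda)_\pm}_p^p,\qquad m_\pm=\norm{(u-\lambda)_\pm}_q^q .
\]
By \eqref{eqPS} and lemma~\ref{lemAdmissible},
\[
 (e_+/m_+)^{n/p}m_+>S_+^n\kappa_p(\ell)^n,\qquad(e_-/m_-)^{n/p}m_->S_+^n\kappa_p(\abs\Omega-\ell)^n .
\]
The quantities \(e_\pm\) and \(m_\pm\) are continuous in \(\lambda\). As \(\lambda\) increases to the essential supremum of \(u\), we have \(m_+\to0\), so that \(e_+/m_+\to\infty\), while \(e_-/m_-\) remains bounded. The opposite happens at the essential infimum. Hence for some \(\lambda\) the two ratios have the same value \(\Lambda\). For this \(\lambda\),
\[
 Q(u)^{n/p}\ge\frac{\norm{\nabla u}_p^n}{\norm{u-\lambda}_q^n}=\Lambda^{n/p}(m_++m_-)>S_+^n .\qedhere
\]
\end{proof}

Let now \(B\) be the unit ball of \(\R^3\) and \(p=\frac{12}7\), so that \(p'=\frac{12}5\), \(\gamma=\frac95\) and \(\sigma=2\pi\). We parametrize the volume by \(v=\frac{2\pi}3\xi^{-3}\), with \(\xi>2^{-1/3}\). Then \(\gamma\tau(v)=\xi^\gamma\), and
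\[
 T(\xi)=\gamma\sigma^{p'-1}\int_v^{\abs B/2}I^{-p'}=\gamma\int_1^\xi(\zeta P(\zeta))^{4/5}\,d\zeta,\qquad\text{where}\quad P=(I_0/I)^3 .
\]

\begin{lemma}\label{lemThree}
For all \(\xi,\zeta>2^{-1/3}\), one has \(T(\xi)+T(\zeta)\le(\xi+\zeta)^\gamma\).
\end{lemma}

\begin{proof}
In dimension three, \(M_2=\frac1{1+s}\) and \(M_3=\frac{2+s}{2(1+s)^2}\). With \(t=\tan\frac\theta2\in(0,1]\), which corresponds to \(\xi\ge1\), the formulas \eqref{eqProfile} become
\[
 I=\frac{8\pi t^2}{(1+t)^2(1+t^2)},\qquad v=\frac{4\pi t^3(4+3t+t^2)}{3(1+t)^3(1+t^2)} .
\]
Hence \(P=\Pi(t)\), where \(\Pi(t)=\frac1{16}(4+3t+t^2)^2(1+t^2)\). Since \(4(1+t^2)\le4+3t+t^2\), we have \(\xi\le\frac{1+t}{2t}\), that is, \(t\le\frac1{2\xi-1}\). Set
\[
 \tilde P(\xi)=\begin{cases}\Pi\bigl(\frac1{2\xi-1}\bigr)&\text{if }\xi\ge1,\\P(\xi)&\text{if }\xi<1,\end{cases}\qquad b(\xi)=\xi\bigl(\tilde P(\xi)-1\bigr),
\]
and define \(\tilde T\) like \(T\), with \(\tilde P\) in place of \(P\). Then \(T\le\tilde T\) and \(\tilde T'=\gamma(\xi+b)^{4/5}\).

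Let \(t_*\) be defined by \(\Pi(t_*)=2\); one has \(0.375<t_*<0.39\). Let \(\xi_*=\frac{1+t_*}{2t_*}\) and \(k=(\xi_*-\frac34)^2\). Then \(b(\xi_*)=\xi_*\) and \(k<(\frac{13}{12})^2<\frac65\). The function \(\beta(\xi)=\frac34+k/(\xi-\frac34)\) is a decreasing involution of \((\frac34,\infty)\) that fixes \(\xi_*\). Define
\[
 \Phi(\xi)=\tfrac12(2\xi_*)^\gamma+\gamma\int_{\xi_*}^\xi(\zeta+\beta(\zeta))^{4/5}\,d\zeta .
\]
For fixed \(\zeta\), the function \((\xi+\zeta)^\gamma-\Phi(\xi)-\Phi(\zeta)\) is minimal at \(\xi=\beta(\zeta)\). Both its partial derivatives vanish along this curve, and it vanishes at \((\xi_*,\xi_*)\). It is therefore nonnegative, and it suffices to prove that \(\tilde T\le\Phi\).

We claim that \(Y=(\xi-\frac34)(b-\frac34)\) is at least \(k\) for \(\xi\le\xi_*\) and at most \(k\) for \(\xi\ge\xi_*\). If \(\xi=\frac{1+t}{2t}\ge1\), then
\[
 Y=\tfrac1{128}\bigl(114+69t+33t^2-10t^4-5t^5-t^6\bigr),
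\]
which is increasing in \(t\in(0,1]\) and equal to \(k\) at \(t_*\). If \(\frac56\le\xi\le1\), the bound \(I\le\pi\) gives \(\xi+b\ge8\xi^{-5}\). The function \((\xi-\frac34)\xi^{-5}\) is minimal on this interval at \(\frac56\), so that
\[
 Y\ge8(\xi-\tfrac34)\xi^{-5}-\bigl(\xi^2-\tfrac9{16}\bigr)\ge\tfrac23\bigl(\tfrac65\bigr)^5-\tfrac7{16}>\tfrac65 .
\]
If \(2^{-1/3}<\xi\le\frac56\), the bound \(I(v)\le I_0(\abs B-v)\) gives \(P\ge(2\xi^3-1)^{-2}>40\). Then \(b-\frac34>30\) and \(Y>0.043\cdot30>\frac65\). The claim is proved, and it shows that \(\tilde T-\Phi\) is maximal at \(\xi_*\).

By concavity, \(\tilde P^{4/5}\le2^{4/5}(1+\frac25(\tilde P-2))\) and \(\xi^{4/5}\le\frac15+\frac45\xi\). Since \(\tilde P\ge2\) on \([1,\xi_*]\) and \(\Phi(\xi_*)=2^{4/5}\xi_*^\gamma\),
\[
 \frac{\tilde T(\xi_*)-\Phi(\xi_*)}{2^{4/5}}\le-1+\frac{18}{25}\int_{t_*}^1(\Pi-2)\frac{2+3t}{10t^3}\,dt=-1+\frac{18}{25}\cdot\frac{H(1)-H(t_*)}{160},
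\]
where
\[
 H(t)=\bigl(16t^{-2}+138\log t\bigr)+\bigl(159t+63t^2+22t^3+5t^4+\tfrac35t^5\bigr).
\]
One has \(H(1)=265.6\). On \([0.375,0.39]\), the first bracket is decreasing and larger than \(-25\), and the second is increasing and larger than \(69\). Thus \(H(t_*)>44\). Since \(\frac{18}{25}\cdot\frac{221.6}{160}<1\), we conclude that \(\tilde T(\xi_*)<\Phi(\xi_*)\).
\end{proof}

\begin{proof}[Proof of theorem~\ref{thmBall}]
For \(p<\frac{12}7\) we apply theorem~\ref{thmMinimal}. For the other exponents, by the monotonicity of \(\kappa_p\), it suffices to check the hypothesis of proposition~\ref{propSplit} for \(p=\frac{12}7\).

Let \(\ell_1+\ell_2=\abs B\). For \(i=1,2\), let \(v_i\in(0,\ell_i)\), let \(\xi_i\) be the corresponding parameter, and set \(R_i=\gamma\sigma^{p'-1}\int_{v_i}^{\ell_i}I^{-p'}\). By the symmetry of \(I\) and lemma~\ref{lemThree},
\[
 R_1+R_2=T(\xi_1)+T(\xi_2)\le(\xi_1+\xi_2)^\gamma .
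\]
On the other hand, by H\"older's inequality,
\[
 (\xi_1+\xi_2)^\gamma\le(R_1+R_2)\Bigl(\bigl(\xi_1^\gamma/R_1\bigr)^{5/4}+\bigl(\xi_2^\gamma/R_2\bigr)^{5/4}\Bigr)^{4/5}.
\]
The last factor is thus at least \(1\). Since \(\kappa_p(\ell_i)^3=\inf_{v_i}(\xi_i^\gamma/R_i)^{5/4}\), this is the required inequality.
\end{proof}

\subsection{Existence by a minimax argument}
We use two known results. By L.~Boccardo and F.~Murat \cite{BM}, if \((u_m)\) converges weakly in \(\mathrm W^{1,p}_{\mathrm{loc}}\) and \(\Delta_pu_m\) is the sum of a bounded sequence in \(\mathrm L^1_{\mathrm{loc}}\) and of a sequence tending to \(0\) in \(\mathrm W^{-1,p'}_{\mathrm{loc}}\), then a subsequence of \((\nabla u_m)\) converges almost everywhere. By \cite{CGS,Sciunzi,Vetois}, every nonzero nonnegative solution \(U\in\mathrm D^{1,p}(\R^n)\) of \(-\Delta_pU=U^{q-1}\) is an Aubin--Talenti function; in particular \(\int U^q=S^n=2S_+^n\).

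\begin{proposition}\label{propCompact}
Let \((u_m)\) be bounded in \(\mathrm W^{1,p}(\Omega)\) and satisfy \eqref{eqNeumann} up to an error that tends to \(0\) in \(\mathrm W^{1,p}(\Omega)^*\). If \(\int_\Omega\abs{u_m}^q\to\ell\in(S_+^n,2S_+^n)\), then \eqref{eqNeumann} has a nonzero solution.
\end{proposition}

\begin{proof}
We pass to subsequences freely. One has \(\int_\Omega\abs{\nabla u_m}^p\to\ell\) and \(u_m\rightharpoonup u\). The gradients converge almost everywhere, so \(u\) solves \eqref{eqNeumann}. Assume by contradiction that \(u=0\). Choose \(x_m\) and \(\eps_m\) such that
\[
 \int_{\Omega\cap B(x_m,\eps_m)}\abs{u_m}^q=\max_{x\in\R^n}\int_{\Omega\cap B(x,\eps_m)}\abs{u_m}^q=\tfrac12S_+^n .
\]
Let \(\varphi_m\) be cutoff functions supported in balls of radius \(\eps_m\). Then
\begin{equation}\label{eqSmall}
 \norm{u_m\nabla\varphi_m}_p\to0\quad\text{implies}\quad\norm{\varphi_mu_m}_q\to0 .
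\end{equation}
Indeed, testing the equation with \(\varphi_m^pu_m\) gives
\[
 \norm{\nabla(\varphi_mu_m)}_p^p\le2^{-p/n}S_+^p\norm{\varphi_mu_m}_q^p+o(1),
\]
and we compare with \eqref{eqCherrier}. Applying \eqref{eqSmall} to fixed cutoff functions, we see that \(\eps_m\to0\).

The sets \(\Omega_m=(\Omega-x_m)/\eps_m\) converge locally to a set \(\Omega_\infty\), which is \(\R^n\) or a half-space. Extend the \(u_m\) to a bounded sequence in \(\mathrm W^{1,p}(\R^n)\). The functions \(U_m=\eps_m^\alpha u_m(x_m+\eps_m\,\cdot\,)\) converge to some \(U\), weakly in \(\mathrm D^{1,p}(\R^n)\) and strongly in \(\mathrm L^p_{\mathrm{loc}}\), and \(\nabla U_m\to\nabla U\) almost everywhere in \(\Omega_\infty\). Hence \(U\) solves \eqref{eqNeumann} in \(\Omega_\infty\). It does not vanish identically there: otherwise \eqref{eqSmall}, applied to finitely many rescaled cutoff functions, would contradict the choice of \(x_m\).

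Test the equation with \(U_\pm\) and use the Sobolev inequality. If \(U_\pm\neq0\) in \(\Omega_\infty\), then \(\int_{\Omega_\infty}U_\pm^q\) is at least \(S_+^n\) in a half-space and at least \(2S_+^n\) in \(\R^n\). Since \(\ell<2S_+^n\), the set \(\Omega_\infty\) is a half-space and \(U\) does not change sign in it. By even reflection and the classification above,
\[
 \int_{\Omega_\infty}\abs{\nabla U}^p=\int_{\Omega_\infty}\abs U^q=S_+^n .
\]
Let \(r_m=u_m-\eps_m^{-\alpha}U((\cdot-x_m)/\eps_m)\). Then \(r_m\to0\) in \(\mathrm L^p(\Omega)\). The Brezis--Lieb lemma \cite{BL}, applied to \(\chi_{\Omega_m}U_m\) and to \(\chi_{\Omega_m}\nabla U_m\), shows that \(\int_\Omega\abs{r_m}^q\) and \(\int_\Omega\abs{\nabla r_m}^p\) both tend to \(\ell-S_+^n>0\). By \eqref{eqCherrier}, \(\ell-S_+^n\ge S_+^n\), a contradiction.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thmNeumann}]
We may assume that \(d_p(\Omega)\) is not achieved. Then \(d_p(\Omega)=S_+\) by lemma~\ref{lemCC}, and \(q\ge n+1>2\) by theorem~\ref{thmMinimal}.

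We represent each class of \(\mathrm W^{1,p}(\Omega)/\R\) by its element that satisfies \(\int\abs u^{q-2}u=0\); this element depends continuously on the class. The functional \(N(u)=\min_\lambda\norm{u-\lambda}_q^q\) is of class \(\mathcal C^1\), with \(N'(u)\varphi=q\int\abs u^{q-2}u\varphi\). Thus \(\mathcal M=\{N=1\}\) is a complete \(\mathcal C^1\) manifold, on which \(Q(u)=\norm{\nabla u}_p^p\). Let
\[
 \mu_0=\inf\bigl\{Q(u):u\in\mathcal M\text{ and }\norm{u_+}_q=\norm{u_-}_q\bigr\}.
\]
We have \(\mu_0>S_+^p\). Otherwise a minimizing sequence would tend weakly to \(0\) by lemma~\ref{lemCC}, and \eqref{eqCherrier}, applied to its positive and negative parts, would give \(\mu_0\ge2^{p/n}S_+^p\).

Consider the functions of proposition~\ref{propBubbles}. When \(s^q+t^q=1\), we have \(s^p+t^p\le2^{p/n}(1-c(s-t)^2)\) and \(\abs{s^{q-1}-t^{q-1}}\le C\abs{s-t}\). Since \(q'<2\), Young's inequality gives
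\[
 Q(sw_i-tw_j)\le2^{p/n}(S_+^p-g_\eps)\bigl(1+C\eps^\gamma+C\eps^{\frac{2n}{q-2}}\bigr).
\]
The assumption \(p\le\frac{n+1}2\) gives \(\gamma\ge1\) and \(q\le\frac{n(n+1)}{n-1}\le2n+2\), whence \(\frac{2n}{q-2}\ge1\). Both exponents are larger than \(1\) unless \(\gamma=1\). In all cases the two error terms are \(o(g_\eps)\). We can therefore fix \(\eps\) such that \(Q(w_1)<\mu_0\) and such that \(Q<2^{p/n}S_+^p\) along the polygonal path with successive vertices
\[
 w_1,\quad-w_2,\quad w_3,\quad-w_1 .
\]

Let \(w\in\mathcal M\) be the normalization of \(w_1\). Let \(\mu\) be the infimum, over all paths from \(w\) to \(-w\) in \(\mathcal M\), of the maximum of \(Q\) along the path. Each such path contains a function with \(\norm{u_+}_q=\norm{u_-}_q\). Hence
\[
 S_+^p\le Q(\pm w)<\mu_0\le\mu<2^{p/n}S_+^p .
\]
The mountain pass theorem on a complete \(\mathcal C^1\) manifold \cite[chapter 3]{Ghoussoub} provides a sequence \((u_m)\) in \(\mathcal M\) such that \(Q(u_m)\to\mu\) and the differential of \(Q|_{\mathcal M}\) at \(u_m\) tends to \(0\). The Lagrange multipliers are identified by testing with \(u_m\). It follows that \(\mu^{1/(q-p)}u_m\) satisfies the hypotheses of proposition~\ref{propCompact} with \(\ell=\mu^{n/p}\).
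\end{proof}

\section{Extremal functions on manifolds}

\begin{proof}[Proof of theorem~\ref{thmManifold}]
We replace \(\sigma\) by \(2\sigma\) and \(S_+\) by \(S\) throughout, so that \(I_0\) becomes the profile of \(\R^n\). Concentration at a point gives \(c_p(M)\le d_p(M)\le S\). The inequality \eqref{eqCherrier} is then due to Aubin \cite{Aubin}, and \eqref{eqPS} remains valid. Lemma~\ref{lemProfile} holds with normal coordinates in place of the flattening maps. Proposition~\ref{propCriterion} and the proof of theorem~\ref{thmLarge} use nothing else about the domain, and they give the first statement.

At a point of positive scalar curvature, the volume \(V(r)\) of small geodesic balls satisfies \(V'\le I_0(V)(1-cV^{2/n})\) (see \cite[proof of proposition 4.2]{BVS}). With this in place of \eqref{eqCurvature}, the proof of proposition~\ref{propBubbles} gives
\[
 Q(w_1)\le(S^p-c\eps^2)\bigl(1+C\eps^{\frac n{q-1}}\bigr).
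\]
The condition \(p<\frac{n(n+2)}{3n+2}\) is equivalent to \(\frac n{q-1}>2\). Hence \(d_p(M)<S\), and lemma~\ref{lemCC} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aubin} T.~Aubin, \emph{Probl\`emes isop\'erim\'etriques et espaces de Sobolev}, J. Differential Geom. 11 (1976).

\bibitem{Bliss} G.\,A.~Bliss, \emph{An integral inequality}, J. London Math. Soc. 5 (1930).

\bibitem{BM} L.~Boccardo and F.~Murat, \emph{Almost everywhere convergence of the gradients of solutions to elliptic and parabolic equations}, Nonlinear Anal. 19 (1992).

\bibitem{BS} J.~Bokowski and E.~Sperner Jr., \emph{Zerlegung konvexer K\"orper durch minimale Trennfl\"achen}, J. Reine Angew. Math. 311/312 (1979).

\bibitem{BVS} V.~Bouchez and J.~Van Schaftingen, \emph{Extremal functions in Poincar\'e--Sobolev inequalities for functions of bounded variation}, arXiv:1001.4651.

\bibitem{BL} H.~Brezis and E.~Lieb, \emph{A relation between pointwise convergence of functions and convergence of functionals}, Proc. Amer. Math. Soc. 88 (1983).

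\bibitem{CGS} L.~Caffarelli, B.~Gidas and J.~Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. 42 (1989).

\bibitem{Cherrier} P.~Cherrier, \emph{Meilleures constantes dans des in\'egalit\'es relatives aux espaces de Sobolev}, Bull. Sci. Math. 108 (1984).

\bibitem{CEG} A.~Cianchi, D.\,E.~Edmunds and P.~Gurka, \emph{On weighted Poincar\'e inequalities}, Math. Nachr. 180 (1996).

\bibitem{CK} M.~Comte and M.\,C.~Knaap, \emph{Existence of solutions of elliptic equations involving critical Sobolev exponents with Neumann boundary condition in general domains}, Differential Integral Equations 4 (1991).

\bibitem{DN} A.\,V.~Demyanov and A.\,I.~Nazarov, \emph{On the existence of extremal functions in Sobolev embedding theorems with critical exponents}, St. Petersburg Math. J. 17 (2006), 773--796.

\bibitem{Ghoussoub} N.~Ghoussoub, \emph{Duality and perturbation methods in critical point theory}, Cambridge University Press, 1993.

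\bibitem{GW} P.~Gir\~ao and T.~Weth, \emph{The shape of extremal functions for Poincar\'e--Sobolev-type inequalities in a ball}, J. Funct. Anal. 237 (2006).

\bibitem{Hersch} J.~Hersch, \emph{Transplantation harmonique, transplantation par modules, et th\'eor\`emes isop\'erim\'etriques}, Comment. Math. Helv. 44 (1969).

\bibitem{KNP} N.\,G.~Kuznetsov, A.\,I.~Nazarov and S.\,V.~Poborchi, \emph{V.\,A.~Steklov and the problem of sharp (exact) constants in inequalities of mathematical physics}, arXiv:1307.8025.

\bibitem{Manakov} V.\,M.~Manakov, \emph{On the best constant in weighted inequalities for Riemann--Liouville integrals}, Bull. London Math. Soc. 24 (1992).

\bibitem{ST} A.~Salda\~na and H.~Tavares, \emph{On the least-energy solutions of the pure Neumann Lane--Emden equation}, NoDEA Nonlinear Differential Equations Appl. 29 (2022).

\bibitem{Schoen} R.~Schoen, \emph{Conformal deformation of a Riemannian metric to constant scalar curvature}, J. Differential Geom. 20 (1984).

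\bibitem{Sciunzi} B.~Sciunzi, \emph{Classification of positive \(\mathcal D^{1,p}(\R^N)\)-solutions to the critical \(p\)-Laplace equation in \(\R^N\)}, Adv. Math. 291 (2016).

\bibitem{Struwe} M.~Struwe, \emph{A global compactness result for elliptic boundary value problems involving limiting nonlinearities}, Math. Z. 187 (1984).

\bibitem{Talenti} G.~Talenti, \emph{Best constant in Sobolev inequality}, Ann. Mat. Pura Appl. 110 (1976).

\bibitem{Vetois} J.~V\'etois, \emph{A priori estimates and application to the symmetry of solutions for critical \(p\)-Laplace equations}, J. Differential Equations 260 (2016).

\bibitem{Weinberger} H.\,F.~Weinberger, \emph{An isoperimetric inequality for the \(N\)-dimensional free membrane problem}, J. Rational Mech. Anal. 5 (1956).

\end{thebibliography}

\end{document}
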